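\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\We}{\mathrm{We}}
\newcommand{\Rey}{\mathrm{Re}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Imag}{Im}

\begin{document}
\title{Non-uniqueness of the weak solutions of the equations of a viscoelastic fluid}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
{\it We show that the global weak solutions of Lions and Masmoudi for the
corotational Oldroyd model are not unique, already in dimension two and
without external force. A fluid at rest, whose extra stress is arbitrarily
small in any given $L^p$, $p<\infty$, may stay at rest or start to move at
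any prescribed time. All these solutions satisfy the energy equality.
Non-uniqueness also holds for every Johnson--Segalman law with slip
parameter $|a|<1$, with a positive definite conformation tensor. In
contrast, bounded weak solutions with a Lipschitz initial velocity are
unique. Both proofs use Lagrangian coordinates, in which the constitutive
law is an ordinary differential equation. The moving solution comes from a
sequence of thin unstable layers, each of which sets off the next thicker
one.}
\end{abstract}

\section{Introduction}

The subject of this article is the uniqueness of the weak solutions to the
equations of an incompressible viscoelastic fluid. The stress is the sum of
a Newtonian part and of an extra stress, which does not diffuse and obeys
the Johnson--Segalman law with slip parameter $a\in[-1,1]$. The value $a=0$
gives the corotational Oldroyd model and $a=1$ gives the Oldroyd B model.
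The fluid fills a periodic box, in 2D or 3D, or the whole plane. No
external force acts on it.

Regular solutions are known to be unique. Guillop\'e and Saut \cite{GS1}
proved local well-posedness in Sobolev spaces in 1990, and Chemin and
Masmoudi \cite{CM} reached critical Besov spaces in 2001. Le Meur \cite{LM}
treated a fluid with a free surface in 2009, and Constantin \cite{Co}
obtained uniqueness in H\"older spaces in 2015. In all these results the
extra stress is continuous.

A second line of work concerns weak solutions. In 2000, Lions and Masmoudi
\cite{LiM} proved that for $a=0$ any data of finite energy give rise to a
global weak solution, in 2D and 3D. This is the analogue of Leray's
theorem. Masmoudi \cite{Ma} extended the theory to several other laws, and
Hu and Lin \cite{HL} built solutions with small discontinuous data for a
related system. To our knowledge, the uniqueness of the solutions of
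\cite{LiM} has remained open. This includes dimension two, where the Leray
solutions of the Navier--Stokes equations are unique.

Shear flows were studied separately. Guillop\'e and Saut \cite{GS2} and
Nohel, Pego and Tzavaras \cite{NPT} proved global existence and uniqueness
for bounded stresses. Malkus, Nohel and Plohr \cite{MNP} described the
instability which, for $|a|<1$, leads to spurt and shear bands. Our
construction uses this instability.

For Newtonian fluids, Buckmaster and Vicol \cite{BV} obtained non-unique
weak solutions outside the energy class. Non-uniqueness was recently proved
for some hyperviscous compressible models of Oldroyd type in 3D
\cite{LQZZ}. In the energy class, Albritton, Bru\'e and Colombo \cite{ABC}
needed three dimensions and a force, and Hou, Wang and Yang \cite{HWY}
announced a computer-assisted proof without force, also in 3D. For the 2D
Euler equations, Yudovich \cite{Yu} proved uniqueness when the vorticity is
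bounded, while Vishik \cite{Vi} disproved it, with a force, when the
vorticity is in $L^p$, $p<\infty$.

Our main result is that the solutions of Lions and Masmoudi are not unique.
It holds in 2D and 3D, without force, for all Reynolds and Weissenberg
numbers, and for stresses that belong to every $L^p$, $p<\infty$. We also
prove that bounded solutions are unique. So the threshold for the stress is
$p=\infty$, as it is for the vorticity in \cite{Yu,Vi}.

We take from \cite{LM} the idea on which both proofs rest. In Lagrangian
coordinates the constitutive law is an ordinary differential equation for
each particle. It costs no derivative and can be solved apart from the
Stokes equations. Other ingredients are borrowed as well. The use of the
time integral of the total stress is due to Andrews \cite{An} and Pego
\cite{Pe}. The idea that a disturbance may climb from infinitely small
scales in finite time goes back to Lorenz \cite{Lo}; see \cite{Pa,CDP} for
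rigorous inverse cascades in other models. The comparison of two rough
solutions through their flows follows Hoff \cite{Ho} and Danchin and Mucha
\cite{DM}.

Section 2 contains the equations, the statements and a sketch of the proof.
In Section 3 we solve the Lagrangian problem for shear flows. Section 4
constructs the solution that leaves the rest state, and Section 5 proves
uniqueness for bounded solutions. The whole plane is treated in an
appendix.

\section{The equations and the sketch of the proof}

We write the Eulerian equations in Subsection 2.1 and their Lagrangian form
in Subsection 2.2. The results are stated in Subsection 2.3.

\subsection{Eulerian equations}

Let $\T=\R/\mathbb Z$. The domain $\Omega$ is $\T^d$, $d=2,3$, or $\R^2$.
We fix the Reynolds number $\Rey>0$, the Weissenberg number $\We>0$ and the
polymeric viscosity $\varepsilon\in(0,1)$, and we set
\[
\nu=1-\varepsilon,\qquad \lambda=1/\We,\qquad \kappa=\nu/\Rey .
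\]
The velocity $u$, the pressure $P$ and the symmetric extra stress $\tau$
satisfy
\begin{equation}\label{euler}
\left\{
\begin{array}{l}
\Rey\,(\partial_tu+u\cdot\nabla u)-\nu\Delta u+\nabla P=\Div\tau,
\qquad \Div u=0,\\[1mm]
\partial_t\tau+u\cdot\nabla\tau
=g_a(\nabla u,\tau)-\lambda\tau+2\varepsilon\lambda D[u],\\[1mm]
u(0)=u_0,\qquad \tau(0)=\tau_0 .
\end{array}\right.
\end{equation}
Here $(\nabla u)_{ij}=\partial_ju_i$, $D[u]$ is the symmetric part of
$\nabla u$, and
\[
g_a(\nabla u,\tau)=L\tau+\tau L^T,\qquad
L=\tfrac{a+1}{2}\nabla u+\tfrac{a-1}{2}\nabla u^T .
\]
When $a=0$, regular solutions satisfy the energy equality
\begin{equation}\label{energy}
\frac{d}{dt}\Big(\varepsilon\Rey\|u\|_{L^2}^2+\frac{\We}{2}\|\tau\|_{L^2}^2\Big)
+2\varepsilon\nu\|\nabla u\|_{L^2}^2+\|\tau\|_{L^2}^2=0 .
\end{equation}
When $a\ne0$, the physically admissible states are those whose conformation
tensor $\mathsf C=I+(a\We/\varepsilon)\tau$ is positive definite.

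\subsection{Lagrangian equations}

Let $X(t,\cdot)$ be the flow of $u$, and let a dot denote the derivative
along its trajectories. The constitutive law reads
\begin{equation}\label{ode}
\dot\tau=g_a(\nabla u,\tau)-\lambda\tau+2\varepsilon\lambda D[u].
\end{equation}
Equivalently $\dot{\mathsf C}=L\mathsf C+\mathsf CL^T-\lambda(\mathsf C-I)$,
so $\mathsf C$ stays positive definite if it is so initially.

We now assume $|a|<1$ and consider shear flows on $\T^d$:
\[
u=v(t,y)e_1,\qquad \tau=\tau(t,y),\qquad y=x_2\in\T ,
\]
with $\tau_{i3}=0$ if $d=3$. The variable $y$ is constant along the
trajectories, so it is a Lagrangian label. Set $k=\sqrt{1-a^2}$ and
$N_\pm=\frac12\big((1-a)\tau_{11}\pm(1+a)\tau_{22}\big)$. The system
(\ref{euler}) is then equivalent to $P=\tau_{22}$,
$\partial_tN_+=-\lambda N_+$ and
\begin{gather*}
\Rey\,v_t=(\nu v_y+\tau_{12})_y,\qquad
\partial_tN_-=k^2v_y\tau_{12}-\lambda N_-,\\
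\partial_t\tau_{12}=v_y(\varepsilon\lambda-N_-)-\lambda\tau_{12}.
\end{gather*}
In the unknowns
\[
V=kv,\qquad Z=\frac{N_-+ik\tau_{12}}{\nu}-G,\qquad \sigma=\Imag Z,
\qquad\text{where } G=\frac{\varepsilon\lambda}{\nu},
\]
the last three equations become
\begin{equation}\label{shear}
V_t=\kappa(V_y+\sigma)_y,\qquad Z_t=-iV_yZ-\lambda(Z+G).
\end{equation}
We always take $V(0)=0$. To remove the velocity gradient from the second
equation, we define
\[
\Psi(t,y)=\int_0^t(V_y+\sigma)\,ds,\qquad U=e^{i\Psi}Z .
\]
Then $V=\kappa\Psi_y$, and (\ref{shear}) is equivalent to
\begin{gather}
\Psi_t=\kappa\Psi_{yy}+\sigma,\qquad \Psi(0)=0,\label{heat}\\
U_t=i\sigma U-\lambda U-\lambda Ge^{i\Psi},\qquad
\sigma=\Imag(e^{-i\Psi}U),\qquad U(0)=Z_0 .\label{U}
\end{gather}

\subsection{Operators, spaces and main results}

\subsubsection{The operators}

The solution of (\ref{heat}) is $\Psi=\HH\sigma$, where
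\[
\HH\sigma(t,y)=\int_0^t\!\!\int_\T H(t-s,y-y')\sigma(s,y')\,dy'\,ds
\]
and $H$ is the periodic heat kernel. For $0<t\le1$,
\begin{equation}\label{kernel}
0\le H(t,y)\le Ct^{-1/2},\qquad\text{and}\qquad
H(t,y)\ge C^{-1}t^{-1/2}\ \text{ if } |y|\le\sqrt t .
\end{equation}
We will use the classical maximal regularity of $\HH$
\cite[Chapters II and IV]{LSU}. If $\sigma\in L^p((0,T)\times\T)$ with
$1<p<\infty$, then $\Psi_t$ and $\Psi_{yy}$ belong to the same space. If
$p>3$, then $\Psi$ and $\Psi_y$ are H\"older continuous. All the
corresponding norms are bounded by $C\|\sigma\|_{L^p}$.

For a given continuous function $\Psi$, (\ref{U}) is an ordinary
differential equation at each $y$. It gives
$\partial_t|U|\le-\lambda|U|+\lambda G$, so its solution is global.
Moreover, for any function $\mu\ge0$,
\begin{equation}\label{b}
|Z_0|\le\mu+G\quad\Longrightarrow\quad
|U(t,y)|\le b(t,y):=e^{-\lambda t}\mu(y)+G .
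\end{equation}
We write $\sigma=\mathcal S(\Psi)$. The \emph{Lagrangian problem} consists
in finding a continuous $\Psi$ such that $\Psi=\HH\mathcal S(\Psi)$.

\subsubsection{The functional spaces}

A \emph{weak solution} is a pair $(u,\tau)$ such that, on every finite time
interval,
\[
u\in L^\infty(0,T;L^2)\cap L^2(0,T;H^1),\qquad \tau\in L^\infty(0,T;L^2),
\]
and which satisfies (\ref{euler}) in the sense of distributions, the
transport terms being written in divergence form. For $a=0$, the solutions
of \cite{LiM} are weak solutions that satisfy the energy inequality. Ours
belong to the smaller space $\mathcal X$ of the pairs such that, for every
$2\le p<\infty$,
\[
u\in C([0,\infty);W^{1,p})\cap C^1([0,\infty);L^p),\qquad
\tau\in C^1([0,\infty);L^p).
\]

\subsubsection{Main results and sketch of the proof}

\begin{theorem}\label{main}
Let $|a|<1$, $0<\beta<1$, and let $\Omega$ be $\T^2$, $\T^3$ or $\R^2$.
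There is a compactly supported symmetric tensor field $\tau_*$ such that
\[
\int_\Omega\big(\exp(|\tau_*|^\beta)-1\big)\,dx<\infty ,
\]
with the following property. For every $c_0>0$, the system (\ref{euler})
with data $u_0=0$, $\tau_0=c_0\tau_*$ admits
\begin{itemize}
\item[(i)] the rest solution $u=0$, $\tau=e^{-\lambda t}\tau_0$;
\item[(ii)] for each $t_*\ge0$, a global weak solution which equals the
rest solution on $[0,t_*]$, and whose velocity does not vanish identically
on any interval $(t_*,t_*+\delta)$.
\end{itemize}
All these solutions belong to $\mathcal X$. If $a=0$, they satisfy the
energy equality (\ref{energy}). If $a\ne0$, their conformation tensor is
positive definite.
\end{theorem}

\begin{theorem}\label{uniq}
Let $a\in[-1,1]$ and $\Omega=\T^d$, $d=2,3$. Let $u_0$ be Lipschitz and
$\tau_0\in L^\infty$. Then (\ref{euler}) has at most one weak solution on
$[0,T]$ such that $u$ and $\tau$ belong to $L^\infty((0,T)\times\Omega)$.
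\end{theorem}

\begin{remark}
The condition $\beta<1$ is sharp for shear flows that start from rest. By
Theorem \ref{lagr}(i) below, such a flow is unique among shear flows as
soon as $\exp(\delta|\tau_0|)$ is integrable for some $\delta>0$. For
general flows, we do not decide the case of exponentially integrable but
unbounded stresses. Theorem \ref{main} says nothing about $a=\pm1$ or about
smooth data.
\end{remark}

The mechanism behind Theorem \ref{main} is the following. In a layer where
$Z_0$ is real and close to a large number $M$, the argument $\chi$ of $U$
satisfies approximately $\chi_t=M\sin(\chi-\Psi)$. The rest state $\chi=0$
is thus unstable, with growth rate $M$. When a layer of thickness $m$ tips
over from $0$ to $\pm\pi$, it creates a disturbance $\Psi$ of size about
$m$, which has a sign because $H\ge0$. A thicker layer with rate $M'$
amplifies this disturbance and tips over in the opposite direction, after a
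time of order $\log(1/m)/M'$. We choose infinitely many layers for which
these times are summable. We then push the $N$-th layer at $t=0$ and prove
that the $n$-th one has tipped over by a time $t_n$ which does not depend
on $N$. The push disappears when $N\to\infty$, but the motion remains.

\section{Solving the Lagrangian problem}

\begin{theorem}\label{lagr}
Let $\mu\ge0$ belong to $L^p(\T)$ for every $p<\infty$, and let
$|Z_0|\le\mu+G$.
\begin{itemize}
\item[(i)] If $e^{\delta\mu}$ is integrable for some $\delta>0$, the
Lagrangian problem has exactly one global solution.
\item[(ii)] Let $\Psi^N$ be global solutions whose data satisfy
$|Z_0^N|\le\mu+G$ and $Z_0^N\to Z_0$ almost everywhere. Then a subsequence
converges locally uniformly to a global solution $\Psi$ with data $Z_0$.
For almost every $y$, $U^N(\cdot,y)\to U(\cdot,y)$ locally uniformly.
\item[(iii)] If $Z_0$ is real, any global solution yields a solution of
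(\ref{shear}) such that $V_t$ is continuous, $V_t(0)=0$,
$V\in C([0,\infty);W^{1,p})$ and $Z\in C^1([0,\infty);L^p)$ for every
$p<\infty$.
\end{itemize}
\end{theorem}

\begin{proof}
(i) On the set $|U|\le\mu+G$, the right-hand side of (\ref{U}) has
Lipschitz constant at most $2\mu+C$ in $U$ and $C(1+\mu)^2$ in $\Psi$. By
Gronwall's lemma, for $t\le T\le1$,
\[
|\mathcal S(\Psi)-\mathcal S(\Psi')|(t,y)
\le C(1+\mu(y))^2e^{2\mu(y)T}\sup_{[0,T]\times\T}|\Psi-\Psi'| .
\]
By (\ref{kernel}), the map $\HH\mathcal S$ is Lipschitz on
$C([0,T]\times\T)$ with constant
$C\sqrt T\int(1+\mu)^2e^{2\mu T}dy$. It is a contraction for a small $T$
that depends only on $\mu$ and on the parameters. The bound $|U|\le\mu+G$
persists, so the argument can be repeated on $[T,2T]$, and so on.

(ii) By (\ref{b}), $|\sigma^N|\le\mu+G$. Hence the $\Psi^N$ are bounded in
a H\"older space on each finite time interval, and a subsequence converges
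locally uniformly. The convergence of $U^N(\cdot,y)$ follows from the
continuous dependence in (\ref{U}). By dominated convergence
$\sigma^N\to\mathcal S(\Psi)$ in every $L^p$, so
$\Psi=\HH\mathcal S(\Psi)$.

(iii) On finite time intervals, $\sigma$, $\Psi_t$ and $\Psi_{yy}$ belong
to every $L^p$. Thus $V=\kappa\Psi_y$ and $Z=e^{-i\Psi}U$ solve
(\ref{shear}), and $Z_t$ belongs to every $L^p$. Since $\sigma(0)=0$, we
have $\Psi_t=\HH\sigma_t$. Therefore $\Psi_t$ and $V_t=\kappa\Psi_{ty}$ are
continuous and vanish at $t=0$. It follows that $V_y=\Psi_t-\sigma$, and
then $Z_t$, are continuous in time with values in every $L^p$.
\end{proof}

\section{A solution that leaves the rest state}

Fix $\beta'\in(\beta,1)$, and then $q$ so large that $Q=q^{\beta'}$
satisfies $4\le Q\le q/100$. For $c_0>0$ and $n\ge1$, set
\[
M_n=c_0q^n,\qquad \ell_n=Q^n,\qquad m_n=e^{-\ell_n},\qquad
I_n=[m_n,2m_n],\qquad t_n=\frac{10\,\ell_{n+1}}{M_n}.
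\]
The layers $I_n$ are disjoint and $t_n$ decreases to $0$. We define
\begin{equation}\label{mu}
\mu=\sum_{n\ge1}M_n\one_{I_n}.
\end{equation}
As $\beta<\beta'$, the function $\exp(C\mu^\beta)$ is integrable for every
$C$. In particular $\mu$ belongs to every $L^p$, $p<\infty$.

\begin{theorem}\label{leave}
For every $c_0>0$, the Lagrangian problem with data $Z_0=\mu-G$ has a
global solution such that $V$ does not vanish identically on any time
interval $(0,\delta)$.
\end{theorem}

The proof occupies Subsections 4.1 to 4.4.

\subsection{The approximate sequence}

Let $Z_0^N$ be equal to $(M_N-G)e^{i/2}$ on $I_N$, to $-G$ on $I_j$ for
$j>N$, and to $\mu-G$ elsewhere. These data are bounded and satisfy
$|Z_0^N|\le\mu+G$. Theorem \ref{lagr}(i), applied with a constant in place
of $\mu$, gives a global solution. Until Subsection 4.4 we drop the index
$N$ from this solution, and we write
$\psi(t)=\|\Psi(t)\|_{L^\infty(\T)}$.

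The positive constants $c$ and $C$ below depend neither on $n$ nor on $N$.
We only consider indices $n\ge n_0-1$ and $N\ge n_0$, where $n_0$ is a
large integer independent of $N$. We often use that
$M_n^jm_n^\delta\to0$ for all $j$ and all $\delta>0$. We may assume that
$t_{n_0-1}\le1$ and $e^{-\lambda t_{n_0-1}}\ge1/2$, and all the times
considered are at most $t_{n_0-1}$.

The exponent of the growth in the $n$-th layer is
\[
A_n(t)=M_n\int_0^te^{-\lambda s}ds,\qquad M_n/2\le A_n'\le M_n .
\]
Our choice of $q$ and $Q$ gives $M_nt_{n+1}\le\ell_{n+1}/10$ and
\begin{equation}\label{scales}
e^{A_n(t_{n+1})}\le m_{n+1}^{-1/10},\qquad
e^{A_n(t_n/2)}\ge m_{n+1}^{-5/2},\qquad m_{n+1}\le m_n^4 .
\end{equation}

On $I_n$, for $n_0\le n\le N$, we write $U=re^{i\chi}$, with $\chi(0)=0$ if
$n<N$ and $\chi(0)=1/2$ if $n=N$. The equation (\ref{U}) becomes
$r_t=-\lambda r-\lambda G\cos(\chi-\Psi)$ and
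\begin{equation}\label{pend}
\chi_t=\rho\sin(\chi-\Psi),\qquad \sigma=r\sin(\chi-\Psi),\qquad
\rho=r+\lambda G/r .
\end{equation}
Since $r(0)=M_n-G$, the equation for $r$ gives $|r-A_n'|\le G$. Hence $r$
does not vanish, and
\begin{equation}\label{rho}
|\rho-A_n'|\le C,\qquad r\le\rho\le2r,\qquad \rho\ge M_n/3 .
\end{equation}
The function $\chi$ is continuous in $(t,y)$ on each layer. Our aim is to
prove, for $n_0\le n\le N$, the property
\begin{equation}\tag{$\mathcal P_n$}
\text{either }\chi(t_n,\cdot)\ge1\text{ on }I_n,\qquad
\text{or }\chi(t_n,\cdot)\le-1\text{ on }I_n .
\end{equation}

\subsection{Uniform estimates}

Fix $n\le N-1$ and $T\le t_n$. For $p\in\{1,\infty\}$ we use the weighted
norms
\[
|f|_p=\Big\|e^{-A_n(t)}\|f(t)\|_{L^\infty(\T)}\Big\|_{L^p(0,T)},\qquad
[f]_p=\Big\|e^{-A_n(t)}\|f(t)\|_{L^1(\T)}\Big\|_{L^p(0,T)} .
\]
By (\ref{kernel}), Young's inequality and
$\int_0^\infty s^{-1/2}e^{-M_ns/2}ds=CM_n^{-1/2}$,
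\begin{equation}\label{young}
|\HH f|_p\le CM_n^{-1/2}[f]_p .
\end{equation}
Let $O_n$ be the complement of $\bigcup_{j>n}I_j$. The first lemma says
that this region reacts only weakly on $\Psi$.

\begin{lemma}\label{outer}
For $p\in\{1,\infty\}$, we have
$|\HH(\sigma\one_{O_n})|_p\le CM_n^{-1/2}|\Psi|_p$.
\end{lemma}

\begin{proof}
Write $U=U_1+iU_2$. On $O_n$ we have $U_2(0)=0$ and $b\le A_n'+G$. From
(\ref{U}),
\[
\partial_tU_2=\sigma U_1-\lambda U_2-\lambda G\sin\Psi,\qquad
\sigma=U_2\cos\Psi-U_1\sin\Psi .
\]
So $|\sigma|\le|U_2|+b|\Psi|$ and
$\partial_t|U_2|\le b|U_2|+(b^2+\lambda G)|\Psi|$. Gronwall's lemma yields,
for $y\in O_n$,
\begin{equation}\label{response}
|\sigma(t,y)|\le C(1+\mu(y))^2
\Big(\psi(t)+\int_0^te^{A_n(t)-A_n(s)}\psi(s)\,ds\Big).
\end{equation}
Since $\mu\in L^2$ and $T\le1$, this gives
$[\sigma\one_{O_n}]_p\le C|\Psi|_p$. We conclude with (\ref{young}).
\end{proof}

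\begin{lemma}\label{upper}
For $n_0-1\le n\le N-1$,
\begin{equation}\label{up1}
\psi(t)\le m_{n+1}^{9/10}e^{A_n(t)}\qquad\text{on }[0,t_n].
\end{equation}
For $n_0\le n\le N$,
\begin{equation}\label{up2}
\psi(t)\le m_n^{4/5}\qquad\text{on }[0,t_n].
\end{equation}
\end{lemma}

\begin{proof}
By (\ref{b}), the integral of $|\sigma|$ outside $O_n$ is at most
$\sum_{j>n}m_j(M_j+G)\le Cm_{n+1}M_{n+1}$. By Lemma \ref{outer} and
(\ref{young}) with $T=t_n$,
\[
|\Psi|_\infty\le CM_n^{-1/2}\big(|\Psi|_\infty+m_{n+1}M_{n+1}\big).
\]
This proves (\ref{up1}) for large $n$. The bound (\ref{up2}) follows from
(\ref{up1}) with the index $n-1$ and from (\ref{scales}).
\end{proof}

We will use the following consequence of (\ref{pend}). On a time interval
where $\psi\le\delta\le1/4$,
\begin{equation}\label{barrier}
\left\{
\begin{array}{ll}
\chi_t>0&\text{when }\delta<\chi<\pi-\delta,\\
\chi_t<0&\text{when }-\pi+\delta<\chi<-\delta
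\text{ or }\pi+\delta<\chi<2\pi-\delta .
\end{array}\right.
\end{equation}

\begin{lemma}\label{tip}
Let $n_0\le n\le N$ and $y\in I_n$. If $\chi(s,y)\ge m_n^{3/5}$ for some
$s\le t_n/2$, then $\chi(t_n,y)\ge1$. The same holds for $-\chi$.
\end{lemma}

\begin{proof}
As long as $m_n^{3/5}\le\chi\le1$, (\ref{up2}) gives $|\Psi|\le\chi/2$.
Then $\sin(\chi-\Psi)\ge\chi/4$ and $\chi_t\ge M_n\chi/12$. So $\chi$
reaches $1$ within a time $8\ell_n/M_n\le t_n/2$. By (\ref{barrier}), it
remains at least $1$ afterwards. The proof for $-\chi$ is the same.
\end{proof}

In particular $(\mathcal P_N)$ holds, since $\chi(0)=1/2$ on $I_N$.

\subsection{From one layer to the next}

\begin{lemma}\label{step}
For $n_0\le n\le N-1$, $(\mathcal P_{n+1})$ implies $(\mathcal P_n)$.
\end{lemma}

\begin{proof}
We write $m=m_{n+1}$, and $\sigma_\pm$ for the positive and negative parts
of $\sigma$. The equations and the preceding estimates are invariant under
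$(\Psi,U)\mapsto(-\Psi,\overline U)$. So we may assume that
$\chi(t_{n+1},\cdot)\ge1$ on $I_{n+1}$, where $\chi(0)$ is $0$ or $1/2$.

\medskip\noindent\emph{Step 1: the shear stress in $I_{n+1}$ is almost
nonnegative.} Let $y\in I_{n+1}$ and $t\le t_n$, and set
$\eta(t)=m^{4/5}e^{A_n(t)}$. By Lemma \ref{upper},
$\sup_{[0,t]}\psi\le\min(\eta(t),1/4)$. We apply (\ref{barrier}) three
times.
\begin{itemize}
\item On $[0,t]$, it gives $\chi(t,y)\le\pi+\eta(t)$.
\item On $[0,t_{n+1}]$ we have $\psi\le m^{4/5}$. If $\chi$ were smaller
than $-m^{4/5}$ at some time, it would remain so until $t_{n+1}$. This is
excluded, so $\chi\ge-m^{4/5}$ on this interval.
\item On $[t_{n+1},t_n]$, $\chi$ remains at least $1$.
\end{itemize}
Hence $-2\eta\le\chi-\Psi\le\pi+2\eta$. Moreover $\chi_t\le2\sigma_+$ by
(\ref{pend}) and (\ref{rho}). We obtain, for $y\in I_{n+1}$ and $t\le t_n$,
\begin{equation}\label{sign}
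\sigma_-(t,y)\le CM_{n+1}m^{4/5}e^{A_n(t)},\qquad
\int_0^{t_{n+1}}\sigma_+(s,y)\,ds\ge\frac14 .
\end{equation}

\medskip\noindent\emph{Step 2: the linear phase in $I_n$.} Let $T$ be the
first time in $[0,t_n/2]$ at which $\max_{I_n}|\chi|=m_n^{1/2}$, and let
$T=t_n/2$ if there is no such time. From now on the weighted norms are
taken on $[0,T]$. On $[0,T]\times I_n$ we have
$|\chi-\Psi|\le2m_n^{1/2}$. So $\chi_t=\tilde\rho\,(\chi-\Psi)$ with
$|\tilde\rho-A_n'|\le C$. As $\chi(0)=0$, we get for $y\in I_n$
\begin{equation}\label{duhamel}
\chi(T,y)=-M_ne^{A_n(T)}\int_0^Te^{-A_n(s)}\omega(s,y)\Psi(s,y)\,ds,
\qquad c\le\omega\le C .
\end{equation}
We claim that
\begin{equation}\label{late}
e^{-A_n(T)}\le m^{1/2}.
\end{equation}
If $T=t_n/2$, this follows from (\ref{scales}). Otherwise (\ref{duhamel})
and (\ref{up1}) give $m^{1/8}\le m_n^{1/2}\le CM_ne^{A_n(T)}m^{9/10}$,
which implies the claim. In particular
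$T\ge\ell_{n+1}/(2M_n)\ge t_{n+1}$.

\medskip\noindent\emph{Step 3: the main part of $\Psi$.} Define
\[
\Psi^+=\HH(\sigma_+\one_{I_{n+1}})\ge0,\qquad
B=[\sigma_+\one_{I_{n+1}}]_1 .
\]
By (\ref{sign}), (\ref{scales}) and (\ref{young}),
\begin{equation}\label{B}
B\ge\tfrac14m^{11/10},\qquad |\Psi^+|_1\le CM_n^{-1/2}B .
\end{equation}
By (\ref{b}) and (\ref{late}), the times later than $T-2/M_n$ contribute to
$B$ at most
\[
Cm\,M_{n+1}M_n^{-1}e^{-A_n(T)}\le Cm^{3/2}\le B/2 .
\]
Now let $s'\le T-2/M_n$, $y\in I_n$ and $y'\in I_{n+1}$. Then
$|y-y'|\le2m_n\le M_n^{-1/2}$. We keep only the times $s$ such that
$1\le M_n(s-s')\le2$, and we use the lower bound in (\ref{kernel}):
\[
\int_{s'}^Te^{-A_n(s)}H(s-s',y-y')\,ds\ge cM_n^{-1/2}e^{-A_n(s')} .
\]
We multiply by $\sigma_+(s',y')$ and integrate in $(s',y')$. This gives
\begin{equation}\label{lower}
\int_0^Te^{-A_n(s)}\Psi^+(s,y)\,ds\ge cM_n^{-1/2}B
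\qquad\text{for all }y\in I_n .
\end{equation}

\medskip\noindent\emph{Step 4: the error terms.} We have
\[
\Psi-\Psi^+=\HH(\sigma\one_{O_n})-\HH(\sigma_-\one_{I_{n+1}})
+\sum_{j\ge n+2}\HH(\sigma\one_{I_j}).
\]
By (\ref{sign}), $[\sigma_-\one_{I_{n+1}}]_1\le CM_{n+1}m^{9/5}$. By
(\ref{b}) and (\ref{scales}),
$\sum_{j\ge n+2}[\sigma\one_{I_j}]_1\le CM_{n+2}m^4$. Both quantities are
at most $m^{3/2}\le4m^{2/5}B$. Lemma \ref{outer} and (\ref{young}) then
give
\[
|\Psi-\Psi^+|_1\le CM_n^{-1/2}
\big(|\Psi-\Psi^+|_1+|\Psi^+|_1+m^{2/5}B\big).
\]
The first term on the right is absorbed by the left-hand side. With
(\ref{B}), we find
\begin{equation}\label{error}
|\Psi-\Psi^+|_1\le C\big(M_n^{-1/2}+m^{2/5}\big)M_n^{-1/2}B .
\end{equation}

\medskip\noindent\emph{Step 5: conclusion.} The bracket in (\ref{error})
tends to $0$ as $n\to\infty$. We insert (\ref{B}), (\ref{lower}) and
(\ref{error}) in (\ref{duhamel}). For all $y\in I_n$,
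\[
cM_n^{1/2}e^{A_n(T)}B\le-\chi(T,y)\le CM_n^{1/2}e^{A_n(T)}B .
\]
If $T=t_n/2$, the left-hand side is at least $c\,m^{-5/2+11/10}>1$, whereas
$|\chi(T,y)|\le m_n^{1/2}$. So $T<t_n/2$ and
$\max_{I_n}|\chi(T,\cdot)|=m_n^{1/2}$. The two bounds above do not depend
on $y$, hence $-\chi(T,y)\ge c\,m_n^{1/2}\ge m_n^{3/5}$ on all of $I_n$.
Lemma \ref{tip} now gives $(\mathcal P_n)$.
\end{proof}

\subsection{Passing to the limit}

By downward induction, $(\mathcal P_n)$ holds for $n_0\le n\le N$. The data
$Z_0^N$ converge pointwise to $\mu-G$. By Theorem \ref{lagr}(ii), a
subsequence of the solutions converges to a global solution with data
$\mu-G$. Fix $n\ge n_0$. On $[0,t_n]\times I_n$ the functions $U^N$ stay
away from $0$, so their arguments converge as well. The limit therefore
satisfies $|\chi(t_n,y)|\ge1$ for almost every $y\in I_n$.

Suppose that $V=0$ on $[0,t_n]$. Then $Z$ remains real by (\ref{shear}), so
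$\sigma=0$, $\Psi=0$ and $\chi=0$ on this interval. This is a
contradiction. Since $t_n\to0$, Theorem \ref{leave} is proved. \qed

\subsection{Proof of Theorem \ref{main} in the periodic case}

Let $\mu_*$ be the function (\ref{mu}) with $c_0=1$, and define
\[
\tau_*=\frac{2\nu\mu_*}{1-a}\,e_1\otimes e_1\quad\text{if }a\ge0,\qquad
\tau_*=-\frac{2\nu\mu_*}{1+a}\,e_2\otimes e_2\quad\text{if }a<0 .
\]
This field has the required integrability. The tensor $a\tau_*$ is
nonnegative, so the initial conformation tensor is positive definite. The
data $\tau_0=c_0\tau_*$ correspond to $Z_0=c_0\mu_*-G$.

The pair $V=0$, $Z=c_0e^{-\lambda t}\mu_*-G$ solves (\ref{shear}); it is
the rest solution. At time $t_*$ it has the form of the data of Theorem
\ref{leave}, with $c_0e^{-\lambda t_*}$ in place of $c_0$. We continue it
after $t_*$ by the solution of that theorem, and we keep
$N_+=e^{-\lambda t}N_+(0)$. By Theorem \ref{lagr}(iii), the resulting pair
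$(u,\tau)$ solves (\ref{euler}) and belongs to $\mathcal X$. For $a=0$,
this regularity allows us to multiply the equations by $u$ and $\tau$,
which gives (\ref{energy}). For $a\ne0$, the conformation tensor stays
positive definite by Subsection 2.2. \qed

\section{Uniqueness of bounded solutions}

In this section we prove Theorem \ref{uniq}. The constants may depend on
$T$, on $u_0$ and on the $L^\infty$ norms of the solutions. The velocity of
a bounded solution need not be Lipschitz, and its stress need not have any
derivative. We therefore compare the solutions particle by particle.

\subsection{Some lemmas}

Let $(u,\tau)$ be a solution as in Theorem \ref{uniq}. Its pressure is
$P=\Delta^{-1}\Div\Div(\tau-\Rey\,u\otimes u)$.

\begin{lemma}\label{exp}
There is $c_1>0$ such that
$\int_0^T\!\int_\Omega\exp\big(c_1(|\nabla u|+|P|)\big)\,dx\,dt<\infty$.
\end{lemma}

\begin{proof}
Let $\mathbb P$ be the Leray projector, and let $f=\tau/\Rey-u\otimes u$,
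which is bounded. Then
\[
\nabla u(t)=e^{\kappa t\Delta}\nabla u_0
+\int_0^t\nabla e^{\kappa(t-s)\Delta}\mathbb P\Div f(s)\,ds .
\]
The first term is bounded. On $\R\times\R^d$, the operator in the second
term is bounded on $L^2$ by Plancherel's theorem. Its kernel $\mathcal K$
consists of second derivatives of the Oseen kernel. It vanishes for $t<0$,
and for $t>0$ it satisfies
\[
|\partial_t^j\nabla^l\mathcal K(t,x)|\le C(\sqrt t+|x|)^{-d-2-l-2j}.
\]
We check H\"ormander's condition for the distance $|t|^{1/2}+|x|$.
Consider a shift of size at most $R$, and the region
$|t|^{1/2}+|x|\ge4R$. Where $|t|>2R^2$, the mean value theorem applies.
The strip $|t|\le2R^2$ contributes at most
$CR^2\int_{|x|>R}|x|^{-d-2}dx\le C$.

By the Calder\'on--Zygmund theorem \cite[Chapter I]{St}, the operator has
norm at most $Cp$ on $L^p$ for $2\le p<\infty$. The same bound holds for
$\Delta^{-1}\Div\Div$, and both bounds pass to the torus by transference.
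So the norms of $\nabla u$ and $P$ in $L^p((0,T)\times\Omega)$ are at most
$Cp$. It remains to sum the exponential series.
\end{proof}

Set $T_0=\min(T,c_1/16)$. Let $u^\delta$ be a mollification of $u$ in
space, $X^\delta$ its flow and $F^\delta=\nabla X^\delta$.

\begin{lemma}\label{flow}
On $[0,T_0]$, the maps $X^\delta$ and their inverses converge uniformly to
the flow $X$ of $u$ and its inverse. The maps $X(t,\cdot)$ preserve the
measure. With $F=\nabla X$, we have $(F^\delta)^{\pm1}\to F^{\pm1}$ in
$L^8((0,T_0)\times\Omega)$. Along almost every trajectory,
$\dot F=(\nabla u)F$ and (\ref{ode}) holds.
\end{lemma}

\begin{proof}
By Lemma \ref{exp}, the function $\sup_{p\ge2}\|\nabla u(t)\|_{L^p}/p$ is
integrable in time. By Morrey's inequality, $u$ is log-Lipschitz in space
with a constant that is integrable in time. Osgood's lemma gives the flow
and the uniform convergence. The invariance of the measure passes to the
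limit.

We will use repeatedly the following fact. If measure-preserving maps
$Y^\delta$ converge uniformly to $Y$ and $f^\delta\to f$ in $L^p$,
$p<\infty$, then $f^\delta\circ Y^\delta\to f\circ Y$ in $L^p$. This
follows by approximating $f$ with continuous functions.

We have
$|(F^\delta)^{\pm1}|\le C\exp\int_0^{T_0}|\nabla u^\delta|\circ X^\delta\,ds$.
Jensen's inequality, for the time average and then for the mollification,
gives
\[
\int_\Omega|(F^\delta)^{\pm1}(t)|^{16}dx
\le\frac C{T_0}\int_0^{T_0}\!\!\int_\Omega e^{16T_0|\nabla u|}\,dx\,ds<\infty .
\]
Moreover $\nabla u^\delta\circ X^\delta\to\nabla u\circ X$ in $L^1$. Along
a subsequence, this convergence holds in $L^1(0,T_0)$ for almost every
label. Then $F^\delta$ converges almost everywhere to the solution of
$\dot F=(\nabla u)F$, $F(0)=I$, and so do the inverses. With the $L^{16}$
bound, this proves the convergence in $L^8$ and identifies $F$ with
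$\nabla X$.

Finally, we test the equation for $\tau$ with
$\varphi\circ(X^\delta)^{-1}$, where $\varphi(t,\cdot)$ is smooth. The
gradient of this test function is bounded in $L^8$, so the term containing
$u-u^\delta$ tends to $0$. In the limit we obtain (\ref{ode}) for
$\tau\circ X$.
\end{proof}

\subsection{The equations for the difference}

Let $(u_i,\tau_i)$, $i=1,2$, be two such solutions with the same data. Let
$X_i$ be their flows on a common interval $[0,T_0]$, and
$\Sigma_i=-P_iI+2\nu D[u_i]+\tau_i$ their total stresses. We set
\[
\Phi=X_2\circ X_1^{-1},\qquad J=\nabla\Phi=(F_2F_1^{-1})\circ X_1^{-1},
\]
\[
w=u_2\circ\Phi-u_1,\qquad
z=\big(J-I,\ J^{-1}-I,\ \tau_2\circ\Phi-\tau_1\big),
\]
\[
\Lambda=1+|\nabla u_1|+|\nabla u_2|\circ\Phi+|P_2|\circ\Phi .
\]
By Lemmas \ref{exp} and \ref{flow}, $\Lambda$ is exponentially integrable
and $z\in L^4$, both on $(0,T_0)\times\Omega$. The chain rule holds for the
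mollified fields and passes to the limit. It gives
$\nabla(u_2\circ\Phi)=(\nabla u_2\circ\Phi)J$. Hence $w\in L^2(0,T_0;H^1)$
and
\begin{equation}\label{E}
E:=\nabla u_2\circ\Phi-\nabla u_1=\nabla w+O(\Lambda|z|),\qquad
\Div w=O(\Lambda|z|).
\end{equation}
The second relation is the trace of the first one.

Along the trajectories of $u_1$,
\[
\dot J=(\nabla u_2\circ\Phi)J-J\nabla u_1,\qquad
(J^{-1})^{\textstyle\cdot}=\nabla u_1J^{-1}-J^{-1}(\nabla u_2\circ\Phi).
\]
These two quantities are $E+O(\Lambda|z|)$ and $-E+O(\Lambda|z|)$. By
(\ref{ode}) and the boundedness of $\tau_2$, the derivative of
$\tau_2\circ\Phi-\tau_1$ is $O(|E|+\Lambda|z|)$. Therefore
\begin{equation}\label{zdot}
|\dot z|\le C\big(|\nabla w|+\Lambda|z|\big),\qquad z(0)=0 .
\end{equation}

To pull back the momentum equation of the second solution, we test it with
$\varphi\circ(\Phi^\delta)^{-1}$, where
$\Phi^\delta=X_2^\delta\circ(X_1^\delta)^{-1}$ and $\varphi$ is a smooth
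vector field. We use the identities
\begin{align*}
(\partial_t+u_2^\delta\cdot\nabla)\big(\varphi\circ(\Phi^\delta)^{-1}\big)
&=\big((\partial_t+u_1^\delta\cdot\nabla)\varphi\big)\circ(\Phi^\delta)^{-1},\\
\nabla\big(\varphi\circ(\Phi^\delta)^{-1}\big)
&=\big(\nabla\varphi\,(\nabla\Phi^\delta)^{-1}\big)\circ(\Phi^\delta)^{-1}.
\end{align*}
We change variables and let $\delta\to0$, which Lemma \ref{flow} allows.
After subtracting the equation of $u_1$, we get
\begin{equation}\label{weq}
\Rey\big(\partial_tw+\Div(w\otimes u_1)\big)
=\Div\big((\Sigma_2\circ\Phi)J^{-T}-\Sigma_1\big),\qquad w(0)=0 .
\end{equation}
The tensor on the right belongs to $L^2((0,T_0)\times\Omega)$. By
(\ref{E}), it is equal to
\[
-(P_2\circ\Phi-P_1)I+\nu(\nabla w+\nabla w^T)+O(\Lambda|z|).
\]

\subsection{Estimates of the difference}

Here $\|\cdot\|$ is the norm of $L^2(\Omega)$. By (\ref{weq}),
$\partial_tw\in L^2(0,T_0;H^{-1})$, so we may test (\ref{weq}) with
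$\mathbb Pw$. The difference of the pressures disappears, and the viscous
term gives $\nu\|\nabla\mathbb Pw\|^2$. By (\ref{E}),
$\|w-\mathbb Pw\|_{H^1}\le C\|\Lambda z\|$. Since $u_1$ is bounded, we
obtain
\begin{equation}\label{west}
\Rey\frac d{dt}\|\mathbb Pw\|^2+\nu\|\nabla w\|^2
\le C\big(\|\mathbb Pw\|^2+\|\Lambda z\|^2\big).
\end{equation}
Let $K\ge1$ be a parameter. The flow $X_1$ preserves the measure, so
(\ref{zdot}) gives
\begin{equation}\label{zest}
\frac d{dt}\|z\|^2\le\frac\nu K\|\nabla w\|^2+C\int_\Omega(K+\Lambda)|z|^2dx .
\end{equation}
Set $\mathcal E=\|z\|^2+K^{-1}\Rey\|\mathbb Pw\|^2$. We add (\ref{zest})
to $K^{-1}$ times (\ref{west}), and we separate the sets $\{\Lambda\le K\}$
and $\{\Lambda>K\}$:
\[
\mathcal E'\le CK\mathcal E+C\int_{\{\Lambda>K\}}\Lambda^2|z|^2dx .
\]
As $z\in L^4$ and $\Lambda$ is exponentially integrable, the integral in
time of the last term is at most $Ce^{-cK}$. The constants do not depend on
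$K$. Hence $\mathcal E(t)\le Ce^{(Ct-c)K}$.

We let $K\to\infty$. For $t<\min(T_0,c/C)$, we find $z=0$ and
$\mathbb Pw=0$, and so $w=0$. This means that
$u_2\circ X_2=u_1\circ X_1$. Thus $X_1=X_2$, and the two solutions coincide
on this interval. Its length depends only on bounds that hold on all of
$[0,T]$, and the solutions are weakly continuous in time. Finitely many
repetitions of the argument complete the proof of Theorem \ref{uniq}. \qed

\appendix
\section{Appendix: the whole plane}

To prove Theorem \ref{main} on $\R^2$, we replace shear flows by circular
flows. Let $y=|x|$, and let $e_1=e_\theta$, $e_2=e_r$ be the polar frame.
We take $u=v(t,y)e_1$ and $\tau=\sum\tau_{ij}(t,y)e_i\otimes e_j$. Then
\[
\nabla u=\gamma\,e_1\otimes e_2+\frac vy\mathcal R,\qquad
\gamma=v_y-\frac vy,\qquad \mathcal R=e_1\otimes e_2-e_2\otimes e_1 .
\]
Since $u\cdot\nabla\tau=g_a(\frac vy\mathcal R,\tau)$, the rotation drops
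out of the constitutive law. The components $\tau_{ij}$ thus satisfy the
equations of Subsection 2.2, with $\gamma$ in place of $v_y$. The radial
momentum equation determines the pressure, and the angular one reads
\[
\Rey\,v_t=y^{-2}\partial_y\big(y^2(\nu\gamma+\tau_{12})\big).
\]
With $\Psi=\int_0^t(k\gamma+\sigma)\,ds$, the equation (\ref{U}) is
unchanged and (\ref{heat}) becomes
\[
\Psi_t=\kappa\big(\Psi_{yy}+y^{-1}\Psi_y-4y^{-2}\Psi\big)+\sigma .
\]
Let $\mathcal D=e_1\otimes e_2+e_2\otimes e_1$. The last equation says that
$\Psi\mathcal D$ solves the heat equation on $\R^2$ with source
$\sigma\mathcal D$, and we have $ku=\kappa\Div(\Psi\mathcal D)$. The kernel
of $\HH$, with respect to $dy'$, is now
\[
H(t,y,y')=\frac{y'}{2\kappa t}\exp\Big(-\frac{y^2+y'^2}{4\kappa t}\Big)
\,\mathsf I_2\Big(\frac{yy'}{2\kappa t}\Big),
\]
where $\mathsf I_j$ is the modified Bessel function. Recall that
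$0\le\mathsf I_2\le\mathsf I_0$, that
$e^{-s}\mathsf I_2(s)\le C(1+s)^{-1/2}$, and that the reverse inequality
holds, with another constant, when $s$ is bounded away from $0$. Hence
$H\ge0$ and $\int H\,dy'\le1$. The upper bound in (\ref{kernel}) holds for
$y'\in[1,2]$ and all $y$. The lower bound holds for $y,y'\in[1,2]$ with
$|y-y'|\le\sqrt t$.

We replace the layers $I_n$ by $1+I_n$, and we define $\mu$ and $\tau_*$ by
the same formulas. Outside $[1,2]$ we have $\mu=0$. There we bound the
sources in $L^\infty$ and use $\int H\,dy'\le1$, instead of using their
$L^1$ norm. With this change, the contraction of Theorem \ref{lagr}(i)
holds for bounded continuous functions. Lemma \ref{outer} also holds,
because by (\ref{response}) this region contributes at most
$CM_n^{-1}|\Psi|_p$. The rest of Subsections 4.1 to 4.3 only involves
sources supported in the layers, and is unchanged.

It remains to check the decay at infinity. Outside $[1,2]$, the proof of
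Lemma \ref{outer} gives the pointwise bound
$|\sigma|\le C\big(|\Psi|+\int_0^t|\Psi|\,ds\big)$ on finite time
intervals. On $[1,2]$ we have $|\sigma|\le\mu+G$. The heat semigroup is a
contraction on $L^p(\R^2)$. So by Gronwall's lemma the Picard iterates, and
therefore $\Psi^N$ and $\sigma^N$, are bounded in
$L^\infty(0,T;L^p(\R^2))$ for $2\le p<\infty$, uniformly in $N$. The
arguments of Theorem \ref{lagr}(ii) and (iii) then apply to
$\Psi\mathcal D$ and $Z+G$, with the maximal regularity of the heat
equation on $\R^2$ and with convergence on compact sets. They show that the
limit is a solution in $\mathcal X$. The proof ends as in Subsections 4.4
and 4.5. \qed

\begin{thebibliography}{99}
\small
\bibitem{ABC} D. Albritton, E. Bru\'e, M. Colombo, Non-uniqueness of Leray
solutions of the forced Navier--Stokes equations, Ann. of Math. 196 (2022),
415--455.
\bibitem{An} G. Andrews, On the existence of solutions to the equation
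$u_{tt}=u_{xxt}+\sigma(u_x)_x$, J. Differential Equations 35 (1980),
200--231.
\bibitem{BV} T. Buckmaster, V. Vicol, Nonuniqueness of weak solutions to
the Navier--Stokes equation, Ann. of Math. 189 (2019), 101--144.
\bibitem{CM} J.-Y. Chemin, N. Masmoudi, About lifespan of regular solutions
of equations related to viscoelastic fluids, SIAM J. Math. Anal. 33 (2001),
84--112.
\bibitem{CDP} A. Cheskidov, M. Dai, S. Palasek, Cascade mechanisms for
Navier--Stokes blow-up, arXiv:2609.26790.
\bibitem{Co} P. Constantin, Lagrangian--Eulerian methods for uniqueness in
hydrodynamic systems, Adv. Math. 278 (2015), 67--102.
\bibitem{DM} R. Danchin, P. B. Mucha, A Lagrangian approach for the
incompressible Navier--Stokes equations with variable density, Comm. Pure
Appl. Math. 65 (2012), 1458--1480.
\bibitem{GS1} C. Guillop\'e, J.-C. Saut, Existence results for the flow of
viscoelastic fluids with a differential constitutive law, Nonlinear Anal.
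15 (1990), 849--869.
\bibitem{GS2} C. Guillop\'e, J.-C. Saut, Global existence and
one-dimensional nonlinear stability of shearing motions of viscoelastic
fluids of Oldroyd type, RAIRO Mod\'el. Math. Anal. Num\'er. 24 (1990),
369--401.
\bibitem{Ho} D. Hoff, Uniqueness of weak solutions of the Navier--Stokes
equations of multidimensional, compressible flow, SIAM J. Math. Anal. 37
(2006), 1742--1760.
\bibitem{HWY} T. Hou, Y. Wang, C. Yang, Nonuniqueness of Leray--Hopf
solutions to the unforced incompressible 3D Navier--Stokes equation,
arXiv:2509.25116.
\bibitem{HL} X. Hu, F. Lin, Global solutions of two-dimensional
incompressible viscoelastic flows with discontinuous initial data, Comm.
Pure Appl. Math. 69 (2016), 372--404.
\bibitem{LSU} O. A. Lady\v zenskaja, V. A. Solonnikov, N. N. Ural'ceva,
Linear and quasilinear equations of parabolic type, Amer. Math. Soc., 1968.
\bibitem{LM} H. V. J. Le Meur, Well-posedness of the equations of a
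viscoelastic fluid with a free boundary, arXiv preprint, November 2009.
\bibitem{LQZZ} H. Li, P. Qu, Z. Zeng, M. Zhang, Sharp non-uniqueness for
the hyper-viscous compressible 3D Oldroyd-type models: beyond the Lions
exponent, arXiv:2609.15073.
\bibitem{LiM} P.-L. Lions, N. Masmoudi, Global solutions for some Oldroyd
models of non-Newtonian flows, Chinese Ann. Math. Ser. B 21 (2000),
131--146.
\bibitem{Lo} E. N. Lorenz, The predictability of a flow which possesses
many scales of motion, Tellus 21 (1969), 289--307.
\bibitem{MNP} D. S. Malkus, J. A. Nohel, B. J. Plohr, Analysis of new
phenomena in shear flow of non-Newtonian fluids, SIAM J. Appl. Math. 51
(1991), 899--929.
\bibitem{Ma} N. Masmoudi, Global existence of weak solutions to macroscopic
models of polymeric flows, J. Math. Pures Appl. 96 (2011), 502--520.
\bibitem{NPT} J. A. Nohel, R. L. Pego, A. E. Tzavaras, Stability of
discontinuous steady states in shearing motions of a non-Newtonian fluid,
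Proc. Roy. Soc. Edinburgh Sect. A 115 (1990), 39--59.
\bibitem{Pa} S. Palasek, Non-uniqueness in the Leray--Hopf class for a
dyadic Navier--Stokes model, arXiv:2407.06179.
\bibitem{Pe} R. L. Pego, Phase transitions in one-dimensional nonlinear
viscoelasticity: admissibility and stability, Arch. Rational Mech. Anal. 97
(1987), 353--394.
\bibitem{St} E. M. Stein, Harmonic analysis, Princeton University Press,
1993.
\bibitem{Vi} M. Vishik, Instability and non-uniqueness in the Cauchy
problem for the Euler equations of an ideal incompressible fluid, Parts I
and II, arXiv:1805.09426 and arXiv:1805.09440.
\bibitem{Yu} V. I. Yudovich, Non-stationary flows of an ideal
incompressible fluid, Zh. Vychisl. Mat. Mat. Fiz. 3 (1963), 1032--1066.
\end{thebibliography}

\end{document}
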